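\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vj}{\mathbf{j}}

\title{Mirrors, cubature and deterministic counting\\ for read-twice branching programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the problem of estimating deterministically the acceptance probability of a branching program that reads each variable at most twice along every path, in an order that may depend on the input. For read-once programs this is elementary. For read-twice programs of arbitrary polynomial size, the published bounds that we know of are exponential in the number $n$ of variables. We give an algorithm with additive error $\eps$ and running time $L^{O(\log^2 n)}\eps^{-O(\log n)}$, where $L$ is the input length. It applies to any product distribution on finite alphabets, and also to probabilistic and to bounded signed programs. In particular, the distance between two free binary decision diagrams, or between two d-DNNF circuits, can be estimated in deterministic quasi-polynomial time. The algorithm builds a small product cubature rule, whose squared error is controlled by integrals of read-twice programs of half the length. Used directly, this recursion would square the accuracy parameter at every level. We add correction terms that cancel the first-order error of the rule, so that only a polynomial factor is lost per level.
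\end{abstract}

{\small
\begin{center}\textbf{Keywords}\end{center}
Derandomization; approximate counting; read-twice branching programs; free binary decision diagrams; multivariate cubature.
}

\section{Introduction}

Consider a branching program $P$ on $n$ Boolean variables, and the problem of estimating, within an additive error $\eps$, the proportion of inputs that it accepts. The program is (syntactically) \emph{read-$k$} if no path tests a variable more than $k$ times. It is \emph{oblivious} if all paths test the variables in one fixed sequence. We are concerned with read-twice programs that need not be oblivious.

Random sampling solves the problem for any program with $O(\eps^{-2})$ evaluations, and the question is what can be done deterministically. If $P$ is read-once, dynamic programming gives the exact answer. There are even pseudorandom generators with polylogarithmic seed, whether the reading order is known \cite{n92,inw94}, unknown \cite{fk18} or adaptive \cite{cltw23}. A second read changes the situation. Deciding whether a read-twice program accepts any input is NP-complete (see \cite{w00}), so additive error is the appropriate goal. Moreover, the current vertex no longer determines the law of the rest of the computation, which also depends on the values of all variables read once so far. Such repeated access to random bits is a classical difficulty in space-bounded derandomization \cite{n93}; see \cite{chw26} and its references for recent work on machines with a bounded number of reads.

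The closest results that we know of are the following.
\begin{itemize}
\item For \emph{oblivious} read-$k$ programs of polynomial size, Gurjar and Volk \cite{gv17} construct a generator with seed length $\tilde O(n^{1-1/2^{k-1}})$, improving on the linear seed of \cite{bpw12}. For $k=2$ this gives time $2^{\tilde O(\sqrt n)}$. The construction extracts monotone subsequences from the reading sequence, and a non-oblivious program has no such sequence.
\item Impagliazzo, Meka and Zuckerman \cite{imz12} fool arbitrary programs of size $s$ with seed length $s^{1/2+o(1)}$. This improves on exhaustive search only for subquadratic size.
\item For non-oblivious read-$k$ programs of polynomial size, Nagao, Seto and Teruyama \cite{nst17} decide satisfiability in time $2^{(1-\Omega_k(1))n}$. They use the decomposition of Borodin, Razborov and Smolensky \cite{brs93}, which is also our first step.
\end{itemize}
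A basic special case is the comparison of two read-once programs, also called free binary decision diagrams (FBDDs). Their equivalence has a well-known randomized test \cite{bcw80}. The set on which they differ is recognized by a read-twice program, so generators for read-once programs are not guaranteed to meet it, even when it has constant density.

{\bf An elementary observation.} Take a few pieces of a read-twice program. A variable that is also read outside these pieces is read at most once inside them. Now take two copies of the pieces, let them share the variables of this kind, and give each copy its own version of the other variables. This \emph{mirrored} program is again read-twice, and it is shorter than the original if the pieces are short. Integrals of mirrored programs express the mean square error made by replacing a block of variables with a small sample. Hence an algorithm for shorter programs can be used to select good samples.

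On its own this is not enough. To certify an error $\eps$ one has to compute a mean square to accuracy $\eps^2$, and after $\log n$ levels of recursion nothing is gained over exhaustive search.

{\bf Contribution.} We show that the sample average can be corrected, using only integrals of shorter read-twice programs, so that the remaining error is bounded by the mean square itself rather than by its square root. Each level of the recursion then loses only a polynomial factor in accuracy. The outcome is a deterministic algorithm that runs in time $n^{O(\log^2 n)}$ for read-twice programs of polynomial size and inverse-polynomial error. To our knowledge it is the first quasi-polynomial algorithm for this problem, and for estimating the distance between two FBDDs. We do not obtain polynomial time, and the method does not extend as it stands to three reads.

Several ingredients are classical. Samples are selected by conditional expectations \cite{r88}, applied to a quadratic potential as in kernel herding \cite{cws10}. Duplicating variables through the Cauchy--Schwarz inequality is standard in communication complexity \cite{bns92}, and the resulting squaring of the error is familiar from \cite{v09}. The correction is a truncated expansion of a product measure, in the manner of Hoeffding \cite{h48} and Smolyak \cite{s63}. Signed corrections have been used to reduce the error for read-once programs in \cite{bcg20,akmpsv20}. What is new here is a choice of potential and of truncation for which both can be computed within the read-twice class, at half the length and at essentially the same accuracy.

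{\bf Outline.} Section \ref{sec:reform} restates the problem for a class of weighted programs that is stable under the operations we need. Section \ref{sec:samples} introduces product samples and their energy. In Section \ref{sec:main} we define the corrected rule and state the main result, Theorem \ref{main}, which is proved in Section \ref{sec:proof}. Section \ref{sec:examples} gives three applications.

\section{Integral reformulation of the counting problem}\label{sec:reform}

Let $x_1,\ldots,x_n$ be independent variables. Each $x_z$ takes at most $q$ values, with given positive rational probabilities. We write $\mu$ for the joint law.

\begin{dfn}
A \emph{program} $P$ is a finite directed acyclic multigraph with a source and a sink, in which every vertex lies on a path from the source to the sink. Each edge is labelled either by a rational constant or by a rational-valued function of one variable, given by its table. In the second case the edge \emph{reads} that variable, even if the function is constant.

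For vertices $u,v$, the \emph{path sum} $P_{uv}(x)$ is the sum, over all paths from $u$ to $v$, of the product of the labels. In particular $P_{uu}=1$. We write $P(x)$ for the path sum from the source to the sink, and
\[ I(P):=\int P\,d\mu . \]
The program is \emph{bounded} if all labels and all path sums take values in $[-1,1]$. It is \emph{read-$k$} if no path reads a variable more than $k$ times. Its \emph{size} is its number of edges.
\end{dfn}

\begin{example}
In an ordinary branching program, label the two edges leaving a test of $x_z$ by $x_z$ and $1-x_z$, and keep only the vertices lying on a path from the source to the accepting sink. (If there is no such path, the answer is $0$.) An input activates at most one path between two given vertices, so the resulting program is bounded, and $I(P)$ is the acceptance probability. Probabilistic branching programs are bounded too, since $P_{uv}(x)$ is then the probability of visiting $v$ when starting from $u$.
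\end{example}

A program is \emph{uniform} if, for each variable, all paths from the source to the sink read it the same number of times. The same then holds for the paths between any two given vertices, as one sees by adding a common prefix and suffix. The \emph{length} of a uniform program is the number of reading edges on a path from the source to the sink. A uniform program of length $\ell$ reads at most $\ell$ distinct variables. We call a program \emph{admissible} if it is bounded, uniform and read-twice. The following normalization is standard.

\begin{lem}\label{lem:uniform}
A bounded read-twice program of size $s$ can be transformed in polynomial time into an admissible program that computes the same function, has size at most $(2n+1)s$, and has length at most $2n$.
\end{lem}
\begin{proof}
Let $r_u(z)\le2$ be the largest number of reads of $x_z$ on a path from the source to $u$. For an edge $e$ from $u$ to $v$, the integer
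\[ d_e(z):=r_v(z)-r_u(z)-\mathbf 1[e\text{ reads }x_z] \]
belongs to $\{0,1,2\}$. Replace $e$ by a path that starts with an edge carrying the label of $e$ and continues, for each $z$, with $d_e(z)$ edges that read $x_z$ and have label identically $1$. Every path from the source to an original vertex $u$ now reads $x_z$ exactly $r_u(z)$ times. Every new path sum is $0$, $1$, or an old path sum multiplied by at most one label. So the new program is admissible.
\end{proof}

We use three operations, all of which preserve boundedness and uniformity.
\begin{itemize}
\item[(i)] \emph{Subprogram:} keep the vertices and edges lying on paths from $u$ to $v$. Path sums between the remaining vertices do not change.
\item[(ii)] \emph{Substitution:} assign values to some variables, so that the edges reading them become constant edges, or replace some variables by fresh ones with the same laws.
\item[(iii)] \emph{Concatenation:} identify the sink of one program with the source of another. The result computes the product, and each of its path sums is zero or a product of at most two old path sums.
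\end{itemize}
The first two preserve the read-twice property. Under concatenation the numbers of reads add up, so this property has to be checked.

\section{Introducing product samples}\label{sec:samples}

\subsection{Cutting a program into segments}

We need the following form of the decomposition of \cite{brs93}.

\begin{lem}\label{lem:cut}
Let $P$ be admissible, of size $s$ and length $\ell\ge16$. In polynomial time one can write $P(x)$ as a sum of at most $s^{15}$ terms $F(x)$. Each $F$ is an admissible program of size at most $s$ and length $\ell$, and is the concatenation of $16$ admissible programs $F_1,\ldots,F_{16}$ of length at most $\ell/8$.
\end{lem}
\begin{proof}
Put $t_i:=\lfloor i\ell/16\rfloor$, so that $1\le t_i-t_{i-1}\le\lceil\ell/16\rceil\le\ell/8$. The \emph{trace} of a path from the source to the sink is $(e_1,\ldots,e_{15})$, where $e_i$ is its $t_i$-th reading edge. There are at most $s^{15}$ traces. By uniformity, a reading edge has the same rank on all paths through it. Hence the paths with a given trace are exactly the paths through $e_1,\ldots,e_{15}$, and the traces can be listed by reachability tests.

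Fix a trace. For $i\le15$, let $F_i$ be the subprogram from the head of $e_{i-1}$ (from the source if $i=1$) to the tail of $e_i$, followed by the edge $e_i$. Let $F_{16}$ be the subprogram from the head of $e_{15}$ to the sink. Then $F_i$ has length $t_i-t_{i-1}$, and the $F_i$ have disjoint edge sets because the graph is acyclic. The paths through their concatenation $F$ are the paths of $P$ with the given trace. Thus $F$ is read-twice, and summing over traces gives $P$.
\end{proof}

Until Section \ref{sec:recursion} we fix one such term $F=F_1\cdots F_{16}$, and we call the $F_i$ its \emph{segments}.

\subsection{Blocks and the product rule}

The \emph{type} of a variable read by $F$ is the set of indices $i$ such that $F_i$ reads it. Since the segments are uniform and $F$ is read-twice, the type belongs to
\[ \cT:=\{a\subseteq\{1,\ldots,16\}: 1\le|a|\le2\}. \]
We set
\[ m:=|\cT|=136,\qquad A:=4^m . \]
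For $a\in\cT$, let the \emph{block} $x_a$ be the tuple of variables of type $a$, and let $\mu_a$ be its law. An empty block ranges over a one-point space. The segment $F_i$ depends only on the blocks $x_a$ with $i\in a$. For $c\in\cT$, the concatenation
\[ F_c:=\prod_{i\in c}F_i \]
is admissible, of size at most $s$ and length at most $\ell/4$.

A \emph{sample of order $M$} is a family $\omega=(\omega_{a,j})_{a\in\cT,\,1\le j\le M}$, in which $\omega_{a,j}$ is a value of the block $x_a$. It defines the empirical measures and their defects
\[ \sigma_a:=\frac1M\sum_{j=1}^M\delta_{\omega_{a,j}},\qquad \rho_a:=\mu_a-\sigma_a . \]
For $H\subseteq\cT$ we also define the hybrid probability measure
\[ \nu^H:=\bigotimes_{a\in\cT}\nu_a^H,\qquad
\nu_a^H:=\begin{cases}\mu_a&\text{if }a\in H,\\ \sigma_a&\text{if }a\notin H.\end{cases} \]
Thus $\int F\,d\nu^{\cT}=I(F)$, whereas the \emph{product rule} $\int F\,d\nu^{\emptyset}$ is an average of $M^m$ values of $F$.

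\subsection{The energy of a sample}

For $c\in\cT$ and $H\subseteq\cT\setminus\{c\}$, let
\begin{equation}\label{eq:D}
D_{c,H}:=\int F_c\;d\rho_c(x_c)\prod_{a\subsetneq c}d\nu_a^H(x_a).
\end{equation}
Here and below $a$ ranges over $\cT$. All blocks with $a\subseteq c$ are integrated out in \eqref{eq:D}, so $D_{c,H}$ is a function of the blocks $x_a$ such that $a$ meets $c$ and $a\not\subseteq c$. The \emph{energy} of the sample is
\begin{equation}\label{eq:Phi}
\Phi(\omega):=\sum_{c\in\cT}\ \sum_{H\subseteq\cT\setminus\{c\}}\int D_{c,H}^2\,d\nu^H .
\end{equation}
This sum has $m2^{m-1}$ terms.

{\bf The obstacle.} We shall see that, by integrating programs of length at most $\ell/2$ to accuracy $\eta$, one can find a sample of energy $O(\ell\eta)$. But the error of the product rule can be of order $\sqrt\Phi$, as happens when a single segment is nonconstant. A recursion based on this rule would need $\eta\le\eps^2$ to reach accuracy $\eps$. We therefore look for a rule whose error is of order $\Phi$.

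\section{Corrected rule and main result}\label{sec:main}

Expanding the product of the measures $\mu_a=\sigma_a+\rho_a$ gives the exact identity
\begin{equation}\label{eq:expansion}
I(F)=\sum_{J\subseteq\cT}T_J,\qquad
T_J:=\int F\,\prod_{a\in J}d\rho_a\prod_{a\notin J}d\sigma_a .
\end{equation}
The product rule is $T_\emptyset$. Call a family $J\subseteq\cT$ \emph{intersecting} if it does not contain two disjoint types. The empty family is intersecting. The \emph{corrected rule} is
\begin{equation}\label{eq:Q}
Q(\omega):=\sum_{J\text{ intersecting}}T_J .
\end{equation}
It involves exact integrals, but only over a fraction of the variables.

\begin{lem}\label{lem:evaluate}
$Q(\omega)$ is an explicit linear combination of at most $AM^m$ integrals $I(P')$, where each $P'$ is admissible, of size at most $s$ and length at most $\ell/2$. The absolute values of the coefficients sum to at most $A$.
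\end{lem}
\begin{proof}
Writing $\rho_a=\mu_a-\sigma_a$, we get
\[ Q(\omega)=\sum_{J\text{ intersecting}}\ \sum_{H\subseteq J}(-1)^{|J\setminus H|}\int F\,d\nu^H . \]
There are at most $4^m=A$ pairs $(J,H)$, and each $H$ that occurs is intersecting. The integral $\int F\,d\nu^H$ is the average of $M^{m-|H|}$ integrals $I(P')$, where $P'$ is obtained from $F$ by substituting a sample point for each block $x_a$ with $a\notin H$.

If $H$ is empty, $P'$ has length $0$. Otherwise pick $c\in H$. The type of every remaining variable belongs to $H$ and so meets $c$. Hence every remaining variable is read by $F_c$, and there are at most $\ell/4$ of them. Each is read at most twice, so $P'$ has length at most $\ell/2$.
\end{proof}

Applying the corrected rule recursively, with samples of small energy, leads to our main result. We denote by $L\ge n\ge2$ the bit length of the input, that is, of the graph, the labels and the laws of the variables.

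\begin{thm}\label{main}
There is a deterministic algorithm that, given a bounded read-twice program $P$ on $n$ independent variables and $\eps\in(0,1/2]$, returns a rational number within $\eps$ of $I(P)$ in time
\[ L^{O(\log^2n)}\,\eps^{-O(\log n)} . \]
In particular, the acceptance probability of a read-twice branching program of polynomial size, oblivious or not, can be estimated to any inverse-polynomial additive error in deterministic time $2^{O(\log^3 n)}$.
\end{thm}

\begin{rmk}
Two points about the statement should be noted.
\begin{itemize}
\item Boundedness is a promise and is not tested. It is automatic for deterministic and probabilistic branching programs.
\item The samples depend on the program, so the theorem does not provide a pseudorandom generator. The implied constants are absolute but large, and we have not tried to reduce them.
\end{itemize}
\end{rmk}

\section{Proof of main result}\label{sec:proof}

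The proof of Theorem \ref{main} has three steps:
\begin{itemize}
\item we bound the error of the corrected rule by a constant times the energy;
\item we construct a sample of small energy from integrals of mirrored programs;
\item we solve the resulting recursion on the length.
\end{itemize}

\subsection{Error of the corrected rule}

\begin{lem}\label{lem:error}
Every sample satisfies $|I(F)-Q(\omega)|\le A\,\Phi(\omega)$.
\end{lem}
\begin{proof}
By \eqref{eq:expansion} and \eqref{eq:Q}, it suffices to show that $|T_J|\le2^m\Phi(\omega)$ whenever $J$ contains two disjoint types $c$ and $c'$. Expand $\rho_a=\mu_a-\sigma_a$ for the other members of $J$. This writes $T_J$ as a signed sum, over $H\subseteq J\setminus\{c,c'\}$, of the integrals
\[ U_H:=\int F\,d\rho_c\,d\rho_{c'}\prod_{a\ne c,c'}d\nu_a^H . \]
Since $c\cap c'=\emptyset$, we can factor
\[ F=F_c\,F_{c'}\,R,\qquad R:=\prod_{i\notin c\cup c'}F_i,\qquad |R|\le1 . \]
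The blocks $x_a$ with $a\subseteq c$ occur only in $F_c$, and those with $a\subseteq c'$ occur only in $F_{c'}$. Integrating these two disjoint families of blocks first gives
\[ U_H=\int D_{c,H}\,D_{c',H}\,R\;d\nu^H . \]
Therefore
\[ |U_H|\le\frac12\int\big(D_{c,H}^2+D_{c',H}^2\big)\,d\nu^H\le\Phi(\omega), \]
and there are at most $2^m$ sets $H$.
\end{proof}

\subsection{Construction of a sample of small energy}

A sample has at most $M\ell$ scalar \emph{coordinates}, namely $M$ values for each variable read by $F$. A \emph{random sample} is obtained by drawing all coordinates independently, each from the law of its variable. Random samples are used only in the analysis.

\begin{lem}\label{lem:mean}
A random sample of order $M$ satisfies $\E\,\Phi\le A/M$.
\end{lem}
\begin{proof}
Fix $c$ and $H$, and condition on the points $\omega_{a,j}$ with $a\ne c$. This determines $\nu_a^H$ for all $a\ne c$. For fixed values of the blocks $x_a$ with $a\not\subseteq c$, we have
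\[ D_{c,H}=\int g\,d\mu_c-\frac1M\sum_{j=1}^M g(\omega_{c,j}),\qquad
g(x_c):=\int F_c\prod_{a\subsetneq c}d\nu_a^H . \]
Here $|g|\le1$ and the points $\omega_{c,j}$ are independent with law $\mu_c$, so the mean square of $D_{c,H}$ is at most $1/M$. Integrate over the fixed blocks, remove the conditioning, and sum over the $m2^{m-1}\le A$ pairs $(c,H)$.
\end{proof}

To derandomize this choice we expand the squares in \eqref{eq:Phi}. Put $\lambda_{a,0}:=\mu_a$ and $\lambda_{a,j}:=\delta_{\omega_{a,j}}$ for $1\le j\le M$. The measures $\mu_a$, $\sigma_a$ and $\rho_a$ are combinations of $\lambda_{a,0},\ldots,\lambda_{a,M}$ with respective coefficient vectors
\[ (1,0,\ldots,0),\qquad \Big(0,\frac1M,\ldots,\frac1M\Big),\qquad \Big(1,-\frac1M,\ldots,-\frac1M\Big). \]
For a given pair $(c,H)$, let $w_c$ be the vector of $\rho_c$, and for $a\ne c$ let $w_a$ be the vector of $\nu_a^H$. Then
\begin{equation}\label{eq:terms}
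\int D_{c,H}^2\,d\nu^H=\sum_{\vj,\vj'}\ \Big(\prod_{a\subseteq c}w_a(j_a)\,w_a(j'_a)\prod_{a\not\subseteq c}w_a(j_a)\Big)\,K_{c,\vj,\vj'}(\omega).
\end{equation}
The sum is over $\vj,\vj'\in\{0,\ldots,M\}^{\cT}$ with $j_a=j'_a$ for all $a\not\subseteq c$, and
\begin{equation}\label{eq:K}
K_{c,\vj,\vj'}(\omega):=\int F_c(x)\,F_c(x')\prod_{a\subseteq c}d\lambda_{a,j_a}(x_a)\,d\lambda_{a,j'_a}(x'_a)\prod_{a\not\subseteq c}d\lambda_{a,j_a}(x_a),
\end{equation}
with the convention $x'_a:=x_a$ for $a\not\subseteq c$. Note that $|K_{c,\vj,\vj'}|\le1$.

In this way $\Phi$ is a sum of $M^{O(1)}$ \emph{terms} (for $M\ge2$), indexed by $(c,H,\vj,\vj')$, whose coefficients do not depend on $\omega$. The \emph{weight} of a set of terms is the sum of the absolute values of their coefficients. A term is \emph{diagonal} if $j_a=j'_a\ne0$ for some $a\subseteq c$. A term \emph{involves} the point $\omega_{a,j}$ if $j_a=j$ or $j'_a=j$; otherwise it does not depend on that point.

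\begin{lem}\label{lem:weights}
The diagonal terms have weight at most $A/M$. So do the terms that involve any one given point $\omega_{a,j}$.
\end{lem}
\begin{proof}
Fix $(c,H)$. The vector $w_c$ has $\ell^1$-norm $2$ and all other $w_a$ have $\ell^1$-norm $1$. Also $|w_a(j)|\le1/M$ for every $a$ and every $j\ne0$. So the terms with $j_c=j'_c\ne0$ have weight $1/M$. For each of the at most two types $a\subsetneq c$, the terms with $j_a=j'_a\ne0$ have weight at most $4/M$. The diagonal terms thus have weight at most $9/M$.

For given $a$ and $j\ne0$, the terms with $j_a=j$ have weight at most $4/M$, and so do those with $j'_a=j$. Both claims follow by summing over $(c,H)$, since $9m2^{m-1}\le A$.
\end{proof}

The next lemma is the reason why the recursion stays within the read-twice class.

\begin{lem}[Mirrored programs]\label{lem:mirror}
Fix the values of any subset of the coordinates of a random sample. For a term that is not diagonal, the conditional expectation of $K_{c,\vj,\vj'}$ equals $I(P')$ for an explicit admissible program $P'$ of size at most $2s$ and length at most $\ell/2$.
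\end{lem}
\begin{proof}
We take for $P'$ the concatenation of two copies of $F_c$, one for $x$ and one for $x'$ in \eqref{eq:K}. Each variable $x_z$ read by $F_c$ is treated according to its type $a$.

Suppose that $a\subseteq c$. In the first copy, if $j_a\ne0$ and the $z$-coordinate of $\omega_{a,j_a}$ has been fixed, substitute its value for $x_z$. Otherwise replace $x_z$ by a fresh variable with the same law. Do the same in the second copy, with $j'_a$ and another fresh variable. Each fresh variable occurs in one copy only, so it is read at most twice.

Suppose that $a\not\subseteq c$. If $j_a\ne0$ and the $z$-coordinate of $\omega_{a,j_a}$ has been fixed, substitute its value in both copies. Otherwise keep $x_z$ as a variable shared by the two copies. Some segment $F_i$ with $i\notin c$ reads $x_z$, so $F_c$ reads it only once, and $P'$ reads it at most twice.

Thus $P'$ is admissible, with the stated size and length. It remains to compare laws. After averaging over the unfixed coordinates of $\omega$, each entry of $x$ or $x'$ for which no value was substituted has the law of its variable, whether it comes from $\lambda_{a,0}$ or from a sample point. Apart from the convention $x'_a=x_a$ for $a\not\subseteq c$, these entries are independent. Indeed, the term is not diagonal, so for $a\subseteq c$ the blocks $x_a$ and $x'_a$ never come from the same sample point. This is the joint law of the variables of $P'$.
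\end{proof}

By an \emph{$\eta$-call} we mean a request for $I(P')$ within $\eta$, where $P'$ is admissible, of size at most $2s$ and length at most $\ell/2$.

\begin{lem}\label{lem:sample}
Let $M\ge2$ and $\eta:=1/(2M\ell)$. A sample of order $M$ with $\Phi(\omega)\le4A/M$ can be found deterministically with $q\ell M^{O(1)}$ $\eta$-calls, and with additional work polynomial in $M$ and in the bit length of $F$.
\end{lem}
\begin{proof}
Let $\Phi^\circ$ be the sum of the terms that are not diagonal. By Lemmas \ref{lem:weights} and \ref{lem:mean},
\[ |\Phi-\Phi^\circ|\le A/M\quad\text{for every sample},\qquad \E\,\Phi^\circ\le2A/M . \]
We fix the coordinates one at a time. Suppose that the next coordinate belongs to the point $\omega_{a,j}$, and let $\Psi$ be the sum of the terms of $\Phi^\circ$ that involve this point. For each of the at most $q$ possible values of the coordinate, we estimate the resulting conditional expectation of $\Psi$, using one $\eta$-call per term as in Lemma \ref{lem:mirror}. By Lemma \ref{lem:weights}, each estimate has error at most $A\eta/M$. We choose a value with the smallest estimate.

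The conditional expectation of $\Phi^\circ-\Psi$ does not depend on this choice. So the chosen value minimizes the conditional expectation of $\Phi^\circ$ up to $2A\eta/M$. A minimum does not exceed an average, hence this step increases the conditional expectation of $\Phi^\circ$ by at most $2A\eta/M$. After at most $M\ell$ steps all coordinates are fixed, and
\[ \Phi^\circ(\omega)\le\frac{2A}M+2A\eta\ell=\frac{3A}M . \]
It follows that $\Phi(\omega)\le4A/M$.
\end{proof}

\begin{rmk}
It is important to estimate $\Psi$ alone. Its weight is $O(1/M)$, which compensates for the $M\ell$ steps. An error of order $\eta$ at each step would force $\eta\le M^{-2}$ and bring back the squaring of the accuracy.
\end{rmk}

\subsection{The recursion}\label{sec:recursion}

All accuracy parameters below are reciprocals of integers. The initial $\eps$ can be put in this form by decreasing it by a factor of at most $2$.

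\begin{lem}[Halving the length]\label{lem:halving}
Let $P$ be admissible, of size $s$ and length $\ell\ge16$. An integer multiple of $\eps$ within $\eps$ of $I(P)$ can be computed deterministically with $(sq/\eps)^{O(1)}$ $\eta$-calls, where
\[ \eta\ge\frac{\eps}{20A^2s^{16}} . \]
The additional work is polynomial in $1/\eps$ and in the bit length of $P$.
\end{lem}
\begin{proof}
Put $M:=10A^2s^{15}/\eps$ and $\eta:=1/(2M\ell)$. The lower bound on $\eta$ holds because $\ell\le s$. For each term $F$ of Lemma \ref{lem:cut}, construct a sample by Lemma \ref{lem:sample} and evaluate $Q(\omega)$ by Lemma \ref{lem:evaluate}, using $\eta$-calls. By Lemma \ref{lem:error}, the result differs from $I(F)$ by at most
\[ A\,\Phi(\omega)+A\eta\le\frac{4A^2}M+\frac AM\le\frac{5A^2}M . \]
There are at most $s^{15}$ terms, so the sum of the results is within $\eps/2$ of $I(P)$. Rounding it to the nearest multiple of $\eps$ adds at most $\eps/2$.
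\end{proof}

We can now prove Theorem \ref{main}. Make $P$ admissible by Lemma \ref{lem:uniform}, apply Lemma \ref{lem:halving}, and answer each call recursively. A program of length less than $16$ reads at most $15$ variables. We integrate it exactly, by evaluating it on at most $q^{15}$ inputs, and round the result. Correctness follows by induction on the length.

The initial length is at most $2n$, so the depth of the recursion is at most $d:=\lfloor\log_2(2n)\rfloor$. The size at most doubles at each level, so all programs that occur have size at most $S:=2n(2n+1)s$, where $s$ is the size of the input program. Their labels are original labels, values of original labels, or $1$, and each of their variables has one of the original laws. Hence they all have bit length $L^{O(1)}$. Every requested accuracy is at least
\[ \eps_*:=\eps\,(20A^2S^{16})^{-d}=\eps\,L^{-O(\log n)} . \]
Each node of the recursion tree therefore has at most $(L/\eps_*)^{O(1)}$ children and performs at most $(L/\eps_*)^{O(1)}$ bit operations of its own. The total time is
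\[ (L/\eps_*)^{O(d)}=L^{O(\log^2n)}\,\eps^{-O(\log n)}, \]
which completes the proof of Theorem \ref{main}. \qed

\section{Examples}\label{sec:examples}

In this section the variables are Boolean, and $\eps,\theta\in(0,1/2]$.

\subsection{Finding an accepted input}

\begin{cor}\label{cor:search}
If a read-twice branching program accepts with probability at least $\eps$, then an accepted input can be found deterministically in time $L^{O(\log^2n)}\eps^{-O(\log n)}$.
\end{cor}
\begin{proof}
Fix the variables one at a time. For both values of the next variable, estimate the conditional acceptance probability within $\eps/(4n)$, and keep the value with the larger estimate. Each step lowers the conditional probability by at most $\eps/(2n)$. At the end it is at least $\eps/2$, so the input obtained is accepted.
\end{proof}

\subsection{Comparing two decision diagrams or circuits}

A d-DNNF is a circuit of $\wedge$ and $\vee$ gates over literals and constants, in which the inputs of each $\wedge$ gate mention disjoint sets of variables, and no two inputs of an $\vee$ gate are true simultaneously \cite{dm02}. Counting is easy for a single FBDD or d-DNNF. The next statement concerns two of them, with no common variable order or decomposition.

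\begin{cor}\label{cor:distance}
Let $f$ and $g$ be given by FBDDs. Under any given rational product distribution, $\Pr[f=g=1]$ and $\Pr[f\ne g]$ can be estimated within $\eps$ in deterministic time $L^{O(\log^2n)}\eps^{-O(\log n)}$. If $\Pr[f\ne g]\ge\eps$, an input on which $f$ and $g$ differ can be found within the same time bound. For d-DNNF circuits the same holds in time $L^{O(\log^3n)}\eps^{-O(\log n)}$.
\end{cor}
\begin{proof}
The concatenation of two bounded read-once programs is bounded and read-twice, and
\[ \Pr[f=g=1]=I(fg),\qquad \Pr[f\ne g]=I(f)+I(g)-2I(fg). \]
These formulas remain valid after fixing variables, so the search proceeds as in Corollary \ref{cor:search}. For d-DNNF circuits, first apply Lemma \ref{lem:dnnf} of the Appendix, which replaces $L$ by $L^{O(\log n)}$.
\end{proof}

\subsection{Large Fourier coefficients}

Let $\mu$ be uniform. For $S\subseteq\{1,\ldots,n\}$, put $\chi_S(x):=(-1)^{\sum_{z\in S}x_z}$ and $\hat f(S):=\int f\chi_S\,d\mu$. Theorem \ref{main} removes the randomness from the algorithm of Kushilevitz and Mansour \cite{km93} when $f$ is given by an FBDD.

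\begin{cor}
Given a bounded read-once program $f$, one can list at most $2/\theta^2$ sets, including every $S$ with $|\hat f(S)|\ge\theta$, in deterministic time $L^{O(\log^2n)}\theta^{-O(\log n)}$.
\end{cor}
\begin{proof}
For $T\subseteq\{1,\ldots,i\}$, Parseval's identity gives
\[ W_i(T):=\sum_{S:\,S\cap\{1,\ldots,i\}=T}\hat f(S)^2=\E\big[f(y,u)\,\chi_T(y)\,f(y',u)\,\chi_T(y')\big], \]
where $y,y'\in\{0,1\}^i$ and $u\in\{0,1\}^{n-i}$ are independent and uniform. The integrand is computed by a bounded read-twice program. For $i=1,\ldots,n$, consider the two extensions of each set kept at the previous stage, starting from the empty set. Estimate $W_i$ within $\theta^2/4$, and keep the sets whose estimate is at least $3\theta^2/4$. All prefixes of a set $S$ with $|\hat f(S)|\ge\theta$ are kept. Every kept set has $W_i(T)\ge\theta^2/2$, and $\sum_TW_i(T)\le1$, so at most $2/\theta^2$ sets are kept at each stage.
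\end{proof}

\section{Conclusion}

We have shown that additive approximate counting for read-twice branching programs can be done in deterministic quasi-polynomial time, with no assumption on the reading order. The proof combines two facts. The energy of a product sample can be controlled by integrating shorter read-twice programs, and after correction the cubature error is linear in this energy.

Two questions remain open. The first is whether polynomial time is possible: our recursion has logarithmic depth and makes at least polynomially many calls at each node. The second concerns more reads. In a read-$k$ program, a variable shared with the outside can be read $k-1$ times by the segments being copied, so the mirrored program is only guaranteed to be read-$(2k-2)$. The class is preserved for $k=2$ but not for $k\ge3$. A certificate of sample quality that avoids this growth would be the natural way to extend Theorem \ref{main} to every fixed $k$.

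\appendix

\section{From d-DNNF circuits to read-once programs}

The following conversion is known, in slightly different forms, from \cite{blrs13,bb19}. We include a proof in order to check boundedness.

\begin{lem}\label{lem:dnnf}
A d-DNNF of size $t$ on $n\ge2$ variables can be converted, in time $(2t)^{O(\log n)}$, into a bounded read-once program computing the same function.
\end{lem}
\begin{proof}
Constant circuits are trivial. Otherwise, at the cost of a constant factor in $t$, we may assume that there are no constants, that all $\wedge$ gates have two inputs, and that every gate feeds the output. Take one vertex per gate and a new sink, and let the output gate be the source. Add edges as follows.
\begin{itemize}
\item Join each literal to the sink by an edge labelled with that literal.
\item Join each $\vee$ gate to each of its inputs by an edge with constant label $1$.
\item For $g=g'\wedge g''$, where $g'$ mentions no more variables than $g''$, insert from $g$ to $g''$ a fresh copy of the program built recursively for $g'$.
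\end{itemize}
In the last case $g'$ mentions at most $n/2$ variables. The recursion therefore has depth at most $\log_2n$, and the program has size $(2t)^{O(\log n)}$. By induction on the circuit, the path sum from a gate $g$ to the sink is the value of $g$. Likewise, each path from $g$ reads only variables mentioned by $g$, and reads each at most once.

The path sum $P_{uv}(x)$ counts the paths from $u$ to $v$ whose labels all equal $1$ at $x$. Suppose that there are two such paths. Choose a path $\alpha$ from the source to $u$ and a path $\beta$ from $v$ to the sink. Since the program is read-once, the variables on $\alpha$ and $\beta$ are distinct and occur on neither of the two paths. Change $x$ on these variables so as to satisfy the literals of $\alpha$ and $\beta$. At the new input the program has value at least $2$, which is impossible. Hence all path sums belong to $\{0,1\}$.
\end{proof}

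\end{document}
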